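\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{A -}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\D}{\mathscr{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Osc}{\mathcal{O}_q}

\title[H\"older estimates for SPDEs with measurable coefficients]{H\"older estimates for SPDEs with monotone semilinearity and measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider semilinear stochastic partial differential equations with gradient noise on a bounded domain in $\R^d$. All coefficients, including those of the noise, are only bounded and measurable, and the monotone semilinear term may grow arbitrarily fast. Neelima and \v{S}i\v{s}ka proved $L^p$-estimates for such equations. We show that for $p>d+2$ the solution is H\"older continuous in space and time, up to the boundary, with a deterministic exponent. For linear equations we bound the $m$-th moment of the H\"older norm with exponent $c\log(m+2)/(m+2)$, for every $m>0$. An example shows that this dependence on $m$ is optimal up to the constant. In particular the De Giorgi--Nash--Moser theorem holds for rough transport noise, but no single exponent serves for all moments.
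\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the continuity of solutions to the stochastic partial differential equation (SPDE)
\begin{equation}\label{eq:spde}
\begin{split}
du_t&=\big(L_tu_t+f_t(u_t,\nabla u_t)+f^0_t\big)dt+(M^k_tu_t+g^k_t)\,dW^k_t\quad\text{on }[0,T]\times\D,\\
u_t&=0\ \text{ on }\partial\D,\qquad u_0=\phi\ \text{ on }\D,
\end{split}
\end{equation}
where repeated indices are summed and
\[
L_tu=\partial_j(a^{ij}_t\partial_iu)+b^i_t\partial_iu+c_tu,\qquad M^k_tu=\sigma^{ik}_t\partial_iu+\mu^k_tu .
\]
The set $\D\subset\R^d$ is bounded and the $W^k$ are independent Wiener processes. The coefficients are random, bounded and measurable, and satisfy the stochastic parabolicity condition. The function $f(y,\xi)$ is one-sided Lipschitz in $y$ and Lipschitz in $\xi$, as in the Allen--Cahn equation.

For Lipschitz $\D$, $|f(y,\xi)|\le K(1+|y|)^{\alpha-1}$ and $p\ge\alpha\ge2$, the main theorem of Neelima and \v{S}i\v{s}ka \cite[Theorem 1]{NS} bounds
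\[
\E\sup_{t\le T}|u_t|^p_{L^p}+\E\int_0^T\!\!\int_\D|\nabla u_t|^2|u_t|^{p-2}\,dxdt
\]
in terms of the $L^p$-norms of $\phi$, $f^0$ and $g$. To pass from this to regularity, they assume that the coefficients are differentiable.

We show that no such assumption is needed for H\"older continuity. If $p>d+2$, then under the hypotheses of their theorem $u$ is H\"older continuous on $[\tau,T]\times\bar\D$ for every $\tau>0$, see Theorem~\ref{thm:main} and Corollary~\ref{cor:NS}. The growth condition on $f$ can be dropped as well. For $f=0$ and $\phi=0$ the estimate reads
\begin{equation}\label{eq:beta}
\E\|u\|^m_{C^{\beta_m}}\le C\,\E\big(\|f^0\|_{L^{p/2}}+\|g\|_{L^p}\big)^m,\qquad
\beta_m:=c_0\,\frac{\log(m+2)}{m+2},
\end{equation}
for all $m>0$, with $c_0>0$ independent of $m$. Theorem~\ref{thm:interior} is the corresponding local estimate, with no boundary condition. One would like an exponent that does not depend on $m$, but Theorem~\ref{thm:sharp} shows that this is impossible. Already for $du=\Delta u\,dt+\sgn(x_1)\partial_1u\,dW$ with smooth initial value, the $m$-th moment of an interior $C^\beta$-norm is infinite once $\beta>(4\log m+C_0)/m$. The condition $p>d+2$ is also sharp, see Remark~\ref{rem:p}.

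For deterministic equations H\"older continuity is the theorem of De Giorgi, Nash and Moser. When $\sigma=0$ the stochastic case can be reduced to it, see Hsu, Wang and Wang~\cite{HWW}. Gradient noise scales like the leading term, and less is known. Denis, Matoussi and Stoica~\cite{DMS} proved boundedness under a smallness condition on $\sigma$, which Dareiotis and Gerencs\'er~\cite{DG15} removed. In~\cite{DG17} the latter authors proved a weak Harnack inequality and deduced almost sure continuity at each fixed point, with a null set depending on the point. The closest result to ours is due to Agresti, Sauerbrey and Veraar~\cite{ASV}. Using stochastic flows on the torus, they obtained H\"older continuity for $\sigma\in C^{3+\delta}$, with an exponent that may be random and without moment bounds. They list three open problems \cite[Section 1.2]{ASV}: rough $\sigma$, a deterministic exponent, and moment bounds. Theorem~\ref{thm:interior}, which applies in particular to periodic solutions, answers all three.

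At the boundary, Krylov~\cite{Kr03} showed that the H\"older exponent can be arbitrarily small even for constant coefficients. Gerencs\'er~\cite{Ge} proved that it is positive on $C^1$ domains when $a\in C^{2+\delta}$ and $\sigma\in C^{3+\delta}$. He also bounds the exponent below in terms of the parabolicity constant, a dependence that we do not track. For recent Schauder estimates, which need regular coefficients, see Tang and Ye~\cite{TY}.

Our proof does not iterate the oscillation over nested cylinders, which is not adapted. It iterates a Gaussian average of $|u_t-k|^q$ at a single time, where $k$ is an adapted constant. Halving the scale twice multiplies the expectation of this average by at most $Cq^{-c}$, with $C$ and $c$ independent of $q$. For large $q$ this outweighs the number of cylinders at each scale. The gain comes from a weak Harnack inequality of reverse hypercontractive type. It combines Nash's Gaussian average of $\log u$ (see~\cite{FS}), the varying exponent of Gross~\cite{Gr} and Borell~\cite{Bo}, and the absorption of the martingale into the dissipation of $\log u$, which is used in~\cite{DG17}.

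Section~\ref{sec:sup} contains supremum estimates and well-posedness. Interior regularity is proved in Section~\ref{sec:int} and regularity up to the boundary in Section~\ref{sec:bdry}. Section~\ref{sec:sharp} gives the example. Each section opens with its main result.

\section{$L^\infty$-estimates for the semilinear equation}\label{sec:sup}

We work on a stochastic basis $(\Omega,\F,(\F_t),\PP)$ satisfying the usual conditions and write $\E_s=\E(\,\cdot\,|\F_s)$. Coefficients and free terms are predictable in $(\omega,t)$, jointly with being Borel in the other variables. Norms in $x$ are written $|\cdot|$ and norms in $(t,x)$ are written $\|\cdot\|$. We put $Q^\tau=[\tau,T]\times\bar\D$ and
\[
\|u\|_{C^\beta(E)}=\sup_E|u|+\sup_{(t,x)\ne(s,y)\in E}\frac{|u_t(x)-u_s(y)|}{(|t-s|^{1/2}+|x-y|)^\beta}.
\]
Functions are identified with their continuous versions when these exist. The letter $\M$ denotes continuous local martingales starting from zero. Fix $0<\kappa\le1\le K$, $\theta\in(0,1)$ and $p>d+2$.

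\begin{assumption}\label{a:dom}
$\D$ is bounded and open, and $|B_\rho(x)\setminus\D|\ge\theta|B_\rho|$ for all $x\in\partial\D$ and $0<\rho\le1$.
\end{assumption}

\begin{assumption}\label{a:coef}
The operator norms of $a$ and $\sigma\colon\R^d\to\ell^2$, and $|b|$, $|c|$, $|\mu|_{\ell^2}$, are at most $K$. The matrix $\bar a^{ij}=a^{ij}-\frac12\sigma^{ik}\sigma^{jk}$ satisfies $\bar a^{ij}\xi_i\xi_j\ge\kappa|\xi|^2$ for all $\xi\in\R^d$.
\end{assumption}

\begin{assumption}\label{a:f}
The function $f=f_t(\omega,x,y,\xi)$ is continuous in $(y,\xi)$, $f(0,0)=0$, and for some nondecreasing $\Lambda\colon[0,\infty)\to[0,\infty)$,
\begin{gather*}
(y-y')\big(f(y,\xi)-f(y',\xi)\big)\le K|y-y'|^2,\\
|f(y,\xi)-f(y,\xi')|\le K|\xi-\xi'|,\qquad |f(y,0)|\le\Lambda(|y|).
\end{gather*}
\end{assumption}

\begin{assumption}\label{a:data}
$\phi$ is an $\F_0$-measurable element of $L^2(\D)$. Almost surely $f^0\in L^2(Q^0)$ and $\K:=\|f^0\|_{L^{p/2}}+\||g|_{\ell^2}\|_{L^p}<\infty$.
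\end{assumption}

Bounded Lipschitz domains satisfy A-\ref{a:dom}. A solution of a linear equation in an open set $G$ means a continuous adapted $L^2(G)$-valued process with paths in $L^2(0,T;H^1(G))$ that satisfies the equation against test functions in $C_0^\infty(G)$. If $G=\D$ and the paths lie in $L^2(0,T;H_0^1(\D))$, we call it a \emph{Dirichlet solution} and extend it by zero outside $\D$.

\begin{definition}
A solution of \eqref{eq:spde} is a continuous adapted $L^2(\D)$-valued process $u$ with $u_0=\phi$ and paths in $L^2(0,T;H^1_0(\D))$ such that, for every $\tau>0$, it is almost surely bounded on $Q^\tau$ and satisfies the equation weakly on $[\tau,T]$.
\end{definition}

\begin{theorem}\label{thm:sup}
Under A-\ref{a:dom} to A-\ref{a:data}, equation \eqref{eq:spde} has a unique solution. For all $m>0$,
\begin{equation}\label{eq:sup1}
\E\|u\|^m_{L^\infty(Q^0)}\le C\,\E(|\phi|_{L^\infty}+\K)^m .
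\end{equation}
For $n\ge2$, $0<m\le n$ and $0<\tau<T$,
\begin{equation}\label{eq:sup2}
\E\Big(\sup_{t\le T}|u_t|^n_{L^n}+\int_0^T\!\!\int_\D|\nabla u|^2|u|^{n-2}dxdt+\|u\|^n_{L^\infty(Q^\tau)}\Big)^{m/n}\le C\,\E(|\phi|_{L^n}+\K)^m .
\end{equation}
The constants depend only on $d,K,\kappa,p,T,|\D|,m$, and in \eqref{eq:sup2} also on $n,\tau$.
\end{theorem}

This theorem is preparatory. For bounded $\phi$ it is essentially contained in \cite{DG15,Ge}, and the proof is the Moser iteration of \cite{DG15} with a cut-off in time. We first record two tools.

\begin{remark}[It\^o's formula]\label{rem:ito}
Let $du=(\partial_jX^j+X^0)dt+Y^kdW^k$ in $G$, with $X$ and $Y$ almost surely square integrable. Let $\Phi\in C^2(\R)$ have bounded second derivative, and let $\eta$ be Lipschitz in $(t,x)$ with compact support in $G$. Then
\begin{equation}\label{eq:ito}
\begin{split}
d\!\int\Phi(u)\eta\,dx={}&\int\Big[\Phi(u)\partial_t\eta-X^j\partial_j(\Phi'(u)\eta)+X^0\Phi'(u)\eta+\tfrac12\Phi''(u)|Y|^2\eta\Big]dxdt\\
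&+\int\Phi'(u)Y^k\eta\,dx\,dW^k .
\end{split}
\end{equation}
This follows by mollifying $u$; see \cite{Kr13} and \cite[Section 3]{DG17}. For almost surely bounded $u$, any $\Phi\in C^2$ is allowed, by stopping. For $G=\R^d$, exponentially decaying weights $\eta$ are allowed, by cutting off.

If $G=\D$ and $|\Phi'(u)|\le C|v|$ for some $v\in L^2(0,T;H^1_0(\D))$, then $\eta$ need not vanish near $\partial\D$. Indeed, let $\mathrm d=\dist(\cdot,\partial\D)$ and multiply $\eta$ by $1\wedge(\mathrm d/\epsilon-1)^+$. The extra term is at most $C\|X1_{\mathrm d<2\epsilon}\|_{L^2}\|v/\mathrm d\|_{L^2}$. It tends to zero by Hardy's inequality $|v/\mathrm d|_{L^2}\le C|\nabla v|_{L^2}$, which holds under A-\ref{a:dom}, see \cite{Ha}.
\end{remark}

\begin{remark}[Lenglart's inequality, see {\cite[Section 3]{DG15}}]\label{rem:leng}
Let $X,A\ge0$ be continuous and adapted, with $A$ nondecreasing. If $\E_0X_\varsigma\le\E_0A_\varsigma$ for all stopping times $\varsigma\le T$, then
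$\E\sup_{t\le T}X_t^\vartheta\le\vartheta^{-\vartheta}(1-\vartheta)^{-1}\E A_T^\vartheta$ for $0<\vartheta<1$.
\end{remark}

\begin{lemma}\label{lem:moser}
Let $u$ be a Dirichlet solution of
\[
du=(Lu+J+\partial_jF^j+F^0)dt+(M^ku+g^k)dW^k,\qquad u_0=\phi,
\]
where $J,F^0\in L^2(Q^0)$ almost surely and $uJ\le K(u^2+|u||\nabla u|)$. Then \eqref{eq:sup1} and \eqref{eq:sup2} hold with $\K=\|F^0\|_{L^{p/2}}+\|F\|_{L^p}+\||g|_{\ell^2}\|_{L^p}$, where $F=(F^1,\dots,F^d)$.
\end{lemma}

\begin{proof}
Let $\K_t$ be $\K$ computed over $(0,t)\times\D$. Put $r=p/(p-2)$, so that $1<r<1+2/d$. For $n\ge2$ and $N\ge1$ define $\Phi$ by $\Phi(0)=\Phi'(0)=0$ and $\Phi''(y)=n(n-1)(|y|\wedge N)^{n-2}$. Then $\Phi(y)\uparrow|y|^n$ as $N\to\infty$, and
\[
0\le\Phi'/y\le\Phi'',\quad y^2\Phi''\le n^2\Phi,\quad(\Phi')^2\le2\Phi\Phi'',\quad\Phi''\le n^2\Phi^{1-2/n}.
\]
Put $z=\Phi(u)^{1/2}$, so that $|\nabla z|^2\le\Phi''(u)|\nabla u|^2$. By \eqref{eq:ito} and Young's inequality, the drift of $|z|^2_{L^2}$ is at most
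\[
-\frac\kappa2\int\Phi''(u)|\nabla u|^2dx+Cn^2\int\big[z^2+z^{2-4/n}(|F|^2+|g|^2)+z^{2-2/n}|F^0|\big]dx .
\]
Let $\zeta\colon[0,T]\to[0,1]$ be Lipschitz and vanish on $[0,s)$. H\"older's and Young's inequalities give
\begin{equation}\label{eq:moser}
\begin{split}
\zeta_t|z_t|^2_{L^2}+\frac\kappa2\int_0^t\!\!\int\zeta\,\Phi''(u)|\nabla u|^2
&\le\zeta_0|z_0|^2_{L^2}+C(n^2+\sup|\zeta'|)\,G_t+\M_t,\\
G_t&:=\K_t^n+\|z\|^2_{L^{2r}((s,t)\times\D)},
\end{split}
\end{equation}
with $C$ independent of $n$ and $N$.

First take $\zeta=1$, $s=0$ and $E_t=\sup_{t'\le t}|z_{t'}|^2_{L^2}+\int_0^t\int\Phi''(u)|\nabla u|^2$. The parabolic Sobolev inequality gives $\|z\|^2_{L^{2+4/d}((0,t)\times\D)}\le CE_t$. By interpolation,
\[
G_t\le\K_t^n+\epsilon E_t+C_\epsilon\int_0^t|z|^2_{L^2}\,dt' .
\]
Also $\langle\M\rangle_t\le C\sup_{t'\le t}|z_{t'}|^2_{L^2}\big(\int_0^t\int\Phi''(u)|\nabla u|^2+n^2G_t\big)$. Stop so that all terms are finite, and take expectations in \eqref{eq:moser} to bound the gradient term. The Burkholder--Davis--Gundy inequality then gives $\E_0E_\varsigma\le C\E_0(|\phi|^n_{L^n}+G_\varsigma)$. Absorbing $\epsilon E_\varsigma$ and using Gronwall's lemma, we get $\E_0E_\varsigma\le C\E_0(|\phi|^n_{L^n}+\K^n_\varsigma)$. Apply Remark~\ref{rem:leng} if $m<n$, and let $N\to\infty$. This bounds the first two terms in \eqref{eq:sup2}, and also $\E\|u\|^m_{L^{n(1+2/d)}}$.

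Now define $n_0r=n(1+2/d)$, $n_{j+1}r=n_j(1+2/d)$, $s_j=\tau(1-2^{-j})$ and
\[
\Gamma_j=\E\big(\K\vee\|u\|_{L^{n_jr}(Q^{s_j})}\big)^m .
\]
We have just bounded $\Gamma_0$. Use \eqref{eq:moser} with exponent $n_j$, $s=s_j$ and $\zeta=1$ on $[s_{j+1},T]$, and add $\K_t^{n_j}$ to both sides. Remark~\ref{rem:leng} with $\vartheta_j=m/n_j<1$, the parabolic Sobolev inequality and $N\to\infty$ give
\[
\Gamma_{j+1}\le\vartheta_j^{-\vartheta_j}(1-\vartheta_j)^{-1}C^{(j+1)\vartheta_j}\,\Gamma_j .
\]
The $\vartheta_j$ decay geometrically, so the product of the factors converges, and \eqref{eq:sup2} follows. For \eqref{eq:sup1}, take $n=2\vee m$, $\zeta=1$ and $s_j=0$, and replace $\K_t$ by $\K_t+|\phi|_{L^\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sup}]
Let $u,\bar u$ be solutions with the same $f^0,g$, and let $e=u-\bar u$. For $s>0$ put $X_t=|e_t|^2_{L^2}+\int_s^t|\nabla e|^2_{L^2}dt'$. It\^o's formula, A-\ref{a:coef} and A-\ref{a:f} give $\E_sX_\varsigma\le C|e_s|^2_{L^2}$ for stopping times $\varsigma\in[s,T]$. Apply the maximal inequality and let $s\to0$ to get
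\begin{equation}\label{eq:stab}
\PP\big(\sup_t|e_t|^2_{L^2}+\|\nabla e\|^2_{L^2}>\epsilon\big)\le\E\min\{1,C|e_0|^2_{L^2}/\epsilon\}.
\end{equation}
This proves uniqueness.

For existence we may localise so that the norms in A-\ref{a:data} are bounded. Suppose first that $\phi$ is bounded. Put $f^N(y,\xi)=f((-N)\vee y\wedge N,\xi)$. The equation with $f^N$ has a unique Dirichlet solution $u^N$ by \cite{KR}, and Lemma~\ref{lem:moser} applies to it with constants independent of $N$. Hence $\PP(\|u^N\|_{L^\infty}>N)\to0$. For $N'>N$, uniqueness shows that $u^N=u^{N'}$ until $|u^N_t|_{L^\infty}$ first exceeds $N$. So the sequence is eventually constant, and its limit is a solution.

For general $\phi$, let $u^j$ be the solution with initial value $(-j)\vee\phi\wedge j$. By \eqref{eq:stab}, the $u^j$ converge in probability in $C([0,T];L^2)\cap L^2(0,T;H^1_0)$ to some $u$. By \eqref{eq:sup2} with $n=2$, they are bounded in probability in $L^\infty(Q^\tau)$. So $f(u^j,\nabla u^j)\to f(u,\nabla u)$ in $L^2(Q^\tau)$ in probability, and $u$ is a solution. The estimates pass to all these limits by Fatou's lemma.
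\end{proof}

\section{Interior regularity}\label{sec:int}

In this section we study the homogeneous equation
\begin{equation}\label{eq:hom}
dv=\big(\partial_j(a^{ij}\partial_iv)+b^i\partial_iv\big)dt+\sigma^{ik}\partial_iv\,dW^k .
\end{equation}
Write $Z_\rho(t,x)=[t-\rho^2,t]\times B_\rho(x)$, and recall $\beta_m$ from \eqref{eq:beta}.

\begin{theorem}\label{thm:interior}
There is $c_0=c_0(d,K,\kappa)>0$ with the following property. Let A-\ref{a:coef} hold on $Z_2(4,0)$, and let $v$ be an almost surely bounded solution of \eqref{eq:hom} there, with no boundary condition. Then for every $m>0$ we have $v\in C^{\beta_m}(Z_1(4,0))$ almost surely, and
\[
\E\|v\|^m_{C^{\beta_m}(Z_1(4,0))}\le C(d,K,\kappa,m)\,\E\|v\|^m_{L^\infty(Z_2(4,0))} .
\]
\end{theorem}

For $b=0$ every solution is locally bounded by \cite[Theorem 2.1]{DG17}, so every solution is locally H\"older continuous. Since the coefficients are only measurable, they may depend on $v$ and $\nabla v$.

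The proof has three steps.
\begin{enumerate}
\item On $\R^d$ we control positive moments of a solution by an energy estimate and negative moments by reverse hypercontractivity (Lemmas~\ref{lem:gauss} and~\ref{lem:rev}).
\item These give a contraction from one scale to the next (Lemmas~\ref{lem:gain} and~\ref{lem:step}). We treat boundary points at the same time, for use in Section~\ref{sec:bdry}.
\item We iterate, localise and apply Campanato's criterion (Lemmas~\ref{lem:decay} to~\ref{lem:camp}).
\end{enumerate}

Extend the coefficients to $\R^d$ by $a=\kappa I$, $b=0$, $\sigma=0$. The change of variables $(t,x)\mapsto(t'+R^2t,x'+Rx)$ with $R\le1$ preserves the form of \eqref{eq:hom} and A-\ref{a:coef}.

Let $\Phi\in C^2$ satisfy $\Phi,\Phi''\ge0$ and $(\Phi')^2\le2\Phi\Phi''$, for instance $\Phi(y)=|y|^q$ with $q\ge2$. Put $K_1=8K^2/\kappa$. Whenever Remark~\ref{rem:ito} applies, \eqref{eq:ito} and Young's inequality give
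\begin{equation}\label{eq:energy}
\begin{split}
d\!\int\Phi(v)\eta^2dx&+\frac\kappa2\int\Phi''(v)|\nabla v|^2\eta^2dxdt\\
&\le\int\Phi(v)\big(\partial_t(\eta^2)+K_1\eta^2+K_1|\nabla\eta|^2\big)dxdt+d\M .
\end{split}
\end{equation}

\begin{remark}[Comparison]\label{rem:comp}
Let $e$ satisfy \eqref{eq:hom}, possibly with an additional nonpositive drift. Suppose this holds either in $\R^d$, or in $\D$ with $e^+\le|w|$ for some $w\in L^2(0,T;H^1_0(\D))$. If $e_s\le0$, then $e_t\le0$ for $t\ge s$. To see this, use \eqref{eq:energy} with $\eta=\exp(-|x|)$, $\Phi(0)=\Phi'(0)=0$ and $\Phi''(y)=y^+\wedge1$, and apply Gronwall's lemma. The same holds up to a stopping time.
\end{remark}

Call an $\F_s$-measurable function $h$ on $\R^d$ \emph{admissible} if $h=k+h'$ with $k\in\R$ and $h'\in L^2\cap L^\infty$ almost surely. Lipschitz functions of $h$ are again admissible. Let $S_{s,t}h$ be $k$ plus the solution of \eqref{eq:hom} in $\R^d$ that starts from $h'$ at time $s$, which exists by \cite{KR}. We call it a \emph{whole-space solution}. The map $S_{s,t}$ is linear over $\F_s$-measurable scalars, fixes constants and preserves order. By Remark~\ref{rem:comp}, a Dirichlet solution with bounded $v_s$ satisfies
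\begin{equation}\label{eq:dom}
|v_t|\le S_{s,t}|v_s|\le|v_s|_{L^\infty}.
\end{equation}
Put
\[
\gamma_\lambda(dx)=(\lambda/\pi)^{d/2}e^{-\lambda|x|^2}dx,\qquad\tau_*=\frac1{64K_1},\qquad\chi=1+\frac1d .
\]
In Lemmas~\ref{lem:gauss} to~\ref{lem:step} \emph{no constant depends on $q$}. Unless stated otherwise, they depend only on $d,K,\kappa$.

\begin{lemma}\label{lem:gauss}
Let $v$ be a whole-space solution or a bounded Dirichlet solution of \eqref{eq:hom}. For $q\ge2$, $1\le\lambda\le8$ and $0\le t-s\le2\tau_*$,
\[
\E_s\Big[\int|v_t|^qd\gamma_{2\lambda}+\int_s^t\!\!\int\big|\nabla|v|^{q/2}\big|^2d\gamma_{2\lambda}\,dt'\Big]\le C\int|v_s|^qd\gamma_\lambda .
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:energy} with $\Phi(y)=|y|^q$ and $\eta^2=\exp(-\lambda_{t'}|x|^2)$, where $\lambda_{t'}$ grows linearly from $\lambda$ to $2\lambda$ on $[s,t]$. Its slope is at least $32K_1\lambda\ge K_1(2\lambda)^2$, so $\partial_t(\eta^2)+K_1|\nabla\eta|^2\le0$. Since $|\nabla|v|^{q/2}|^2\le\Phi''(v)|\nabla v|^2$, Gronwall's lemma finishes the proof.
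\end{proof}

\begin{lemma}\label{lem:rev}
There is $\nu_0\in(0,\frac12)$ such that, if $\tau_*/2\le s'-s\le\tau_*$ and $h$ is admissible and bounded below by a positive constant, then
\[
\E_s\int(S_{s,s'}h)^{-\nu_0}d\gamma_{16}\le C\Big(\int h^{\nu_0}d\gamma_{16}\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_{16}$, $V_t=S_{s,t}h$ and $w=\log V$. By localisation at time $s$ we may assume that $w$ is bounded. Let $\nu=\nu(t)$ decrease linearly from $\nu_0$ to $-\nu_0$ on $[s,s']$, so that $|\nu'|\le4\nu_0/\tau_*$. Define
\[
P=\int V^\nu d\gamma,\qquad Y=\frac1\nu\log P,\qquad\varphi^2=\frac{V^\nu}P,\qquad I=\int|\nabla w|^2\varphi^2d\gamma,
\]
with $Y=\int w\,d\gamma$ when $\nu=0$. There is no singularity at $\nu=0$. Indeed, $Y=\nu^{-1}\log(1+\nu X)$ is a smooth function of $\nu$ and of
\[
X=\int\frac{V^\nu-1}{\nu}\,d\gamma=\sum_{j\ge1}\frac{\nu^{j-1}}{j!}\int w^jd\gamma ,
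\]
and \eqref{eq:ito} applies to this series term by term. We obtain
\begin{equation}\label{eq:Y}
\begin{split}
dY={}&\Big[\nu'\mathcal E+(1-\nu)\int\bar a^{ij}\partial_iw\,\partial_jw\,\varphi^2d\gamma+\int(32a^{ij}x_j+b^i)\partial_iw\,\varphi^2d\gamma\Big]dt\\
&+d\M-\frac\nu2\,d\langle\M\rangle,
\end{split}
\end{equation}
where
\[
\mathcal E=\nu^{-2}\int\varphi^2\log\varphi^2\,d\gamma,\qquad d\M=\int\sigma^{ik}\partial_iw\,\varphi^2d\gamma\,dW^k .
\]
In particular $d\langle\M\rangle\le K^2I\,dt$.

We have $\int\varphi^2d\gamma=1$ and $\int|\nabla\varphi|^2d\gamma=\nu^2I/4$. The logarithmic Sobolev inequality \cite{Gr} states that $\int\varphi^2\log\varphi^2d\gamma\le\frac1{16}\int|\nabla\varphi|^2d\gamma$. Hence $0\le\mathcal E\le I$. Integration by parts gives
\[
32\int|x|^2\varphi^2d\gamma=d+2\int\varphi\,x\cdot\nabla\varphi\,d\gamma,
\]
and so $\int|x|^2\varphi^2d\gamma\le d+\nu^2I$. The full drift in \eqref{eq:Y} is therefore at least
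\[
\Big(\frac\kappa2-\frac{4\nu_0}{\tau_*}-32K\nu_0-\frac{K^2\nu_0}2\Big)I-K(1+32\sqrt d)\sqrt I .
\]
If $\nu_0$ is small, this is at least $\frac\kappa4I-C\ge\frac12\nu_0K^2I-C$. Consequently
\[
e^{-\nu_0Y_{s'}}\le Ce^{-\nu_0Y_s}\exp\big(-\nu_0\M_{s'}-\tfrac12\nu_0^2\langle\M\rangle_{s'}\big).
\]
The last factor has conditional expectation at most one. Finally, $e^{-\nu_0Y_{s'}}=\int V_{s'}^{-\nu_0}d\gamma$ and $e^{-\nu_0Y_s}=(\int h^{\nu_0}d\gamma)^{-1}$.
\end{proof}

From now on $c_1=\nu_0/(2d+2)$.

\begin{lemma}\label{lem:gain}
Let $q\ge4$, $\theta_0>0$ and $\tau_*/2\le s'-s\le\tau_*$. Let $h$ be admissible with
\[
\int|h|^{q\chi}d\gamma_8\le1\quad\text{and}\quad\gamma_{16}(h\le0)\ge\theta_0\quad\text{almost surely}.
\]
Then, with $\delta=c_1\log q/(2q)$ and $C=C(d,K,\kappa,\theta_0)$,
\[
\E_s\int|S_{s,s'}h+\delta|^qd\gamma_{16}\le Cq^{-c_1/4}.
\]
\end{lemma}

\begin{proof}
Write $S=S_{s,s'}$, $v=Sh$ and $\hat\E=\E_s\int\cdot\,d\gamma_{16}$, and let $\hat\PP$ be the corresponding probability. Lemma~\ref{lem:gauss} gives $\hat\E|v|^{q\chi}\le C$.

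Put $\epsilon=q^{-1/2}$, $h_1=(1-h)^++\epsilon$ and $h_2=(h-1)^+$. Then $1-v=Sh_1-\epsilon-Sh_2$. So $v>1-\epsilon$ implies $Sh_1<3\epsilon$ or $Sh_2>\epsilon$. Since $h_1\ge1$ on $\{h\le0\}$, Lemma~\ref{lem:rev} gives $\hat\PP(Sh_1<3\epsilon)\le C\epsilon^{\nu_0}$. Since $h_2\le2q^{-1}|h|^{q\chi/2}$, Lemma~\ref{lem:gauss} with exponent $2$ gives $\hat\E(Sh_2)^2\le Cq^{-2}$, and so $\hat\PP(Sh_2>\epsilon)\le C/q$. Therefore
\[
\hat\PP(v>1-\epsilon)\le Cq^{-\nu_0/2}.
\]
Note that $\delta\le\epsilon/2$ and $1-1/\chi=1/(d+1)$. By H\"older's inequality,
\begin{align*}
\hat\E\big((v+\delta)^+\big)^q&\le(1-\epsilon/2)^q+(1+\delta)^q\,\hat\E\big[1_{v>1-\epsilon}(1\vee|v|)^q\big]\\
&\le e^{-\sqrt q/2}+Cq^{c_1/2}q^{-c_1}.
\end{align*}
For the negative part the gain comes from the shift. If $|v|\le2$, then $(v+\delta)^-\le(1-\delta/2)|v|$. If $|v|>2$, then $((v+\delta)^-)^q\le2^{-q/d}|v|^{q\chi}$. Hence
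\[
\hat\E\big((v+\delta)^-\big)^q\le Ce^{-q\delta/2}+C2^{-q/d}\le Cq^{-c_1/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
Let $q\ge4$, let $v$ be a whole-space solution on $[0,\tau_*]$, and let $k$ be an $\F_0$-measurable number. Then there is an $\F_{\tau_*}$-measurable number $k'$ with
\[
\E\int|v_{\tau_*}-k'|^qd\gamma_{16}\le Cq^{-c_1/4}\,\E\int|v_0-k|^qd\gamma_1 .
\]
The same holds with $k=k'=0$ for a bounded Dirichlet solution of \eqref{eq:hom} if $|B_1\setminus\D|\ge\theta|B_1|$. In that case $C$ also depends on $\theta$.
\end{lemma}

\begin{proof}
Let $z=|v-k|^{q/2}$ and $\Gamma=\E\int z_0^2\,d\gamma_1$. By Lemma~\ref{lem:gauss} there is a deterministic $s\in[0,\tau_*/2]$ with $\E\int(z_s^2+|\nabla z_s|^2)d\gamma_2\le C\Gamma$. Apply the embedding $H^1(\R^d)\subset L^{2\chi}(\R^d)$ to $z_se^{-2|x|^2}$. Since $4\chi\le8$, we get
\[
\E\,\Xi^q\le C\Gamma,\qquad\text{where}\quad\Xi=\Big(\int|v_s-k|^{q\chi}d\gamma_8\Big)^{1/(q\chi)}.
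\]
Below we take $h=0$ on $\{\Xi=0\}$.

In the whole-space case, choose an $\F_s$-measurable sign $\iota$ such that $h=\iota(v_s-k)/\Xi$ satisfies $\gamma_{16}(h\le0)\ge\frac12$. With $k'=k-\iota\delta\Xi$ we have $v_{\tau_*}-k'=\iota\Xi(S_{s,\tau_*}h+\delta)$.

In the Dirichlet case, let $h=|v_s|/\Xi$. It vanishes outside $\D$, so $\gamma_{16}(h\le0)\ge c(d)\theta$. By \eqref{eq:dom}, $|v_{\tau_*}|\le\Xi(S_{s,\tau_*}h+\delta)$.

In both cases, multiply the estimate of Lemma~\ref{lem:gain} by the $\F_s$-measurable factor $\Xi^q$ and take expectations.
\end{proof}

Put
\[
\varkappa=\varkappa(q)=\frac{c_1\log q}{8\log4}.
\]
Fix $q_0\ge4$ so large that, for all $q\ge q_0$, the factor in Lemma~\ref{lem:step} is at most $q^{-c_1/8}=4^{-\varkappa}$, and $\varkappa\ge16(d+2)$. In the Dirichlet case $q_0$ depends on $\theta$. From now on $q\ge q_0$, and constants may depend on $q$. Define
\[
\Osc(v;Z)=\inf_{k\in\R}\frac1{|Z|}\int_Z|v-k|^q\,dxdt .
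\]

\begin{lemma}\label{lem:decay}
Let $0<\rho\le R\le1$ and $Z=Z_\rho(\bar t,\bar x)$. Let $v$ solve \eqref{eq:hom} on $[\bar t-R^2,\bar t\,]$, and let $H=|v_{\bar t-R^2}|_{L^\infty}$.
\begin{enumerate}[(i)]
\item If $v$ is a whole-space solution, then $\E\,\Osc(v;Z)\le C(\rho/R)^\varkappa\,\E H^q$.
\item If $v$ is a Dirichlet solution, A-\ref{a:dom} holds and $\bar x\in\partial\D$, then
\[
\E\frac1{|Z|}\int_Z|v|^q\,dxdt\le C(\rho/R)^\varkappa\,\E H^q .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|v|\le H$, we may assume $\rho\le\sqrt{\tau_*}R$. Let $R_j=4^{-j}R$ and $t_j=\bar t-\frac{16}{15}\tau_*R_j^2$, so that $t_{j+1}-t_j=\tau_*R_j^2$. The dilation $x\mapsto x/4$ maps $\gamma_1$ to $\gamma_{16}$. Start from $k_0=0$ and apply Lemma~\ref{lem:step} at each scale $R_j$. This gives $\F_{t_j}$-measurable numbers $k_j$, all zero in case (ii), such that
\[
\E\int|v_{t_j}(\bar x+R_jx)-k_j|^q\,\gamma_1(dx)\le4^{-j\varkappa}\,\E H^q .
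\]
By Lemma~\ref{lem:gauss} with $\lambda=1$, the same bound holds up to a constant at every time in $[t_j,\bar t\,]$, with $\gamma_2$ in place of $\gamma_1$. Choose $j$ with $\sqrt{\tau_*}R_{j+1}<\rho\le\sqrt{\tau_*}R_j$. Then $Z\subset[t_j,\bar t\,]\times B_{R_j}(\bar x)$, and the two sets have comparable volume.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\rho\le2^{-8}$ and $\varrho=\rho^{1/2}$. Let $v$ solve \eqref{eq:hom} in $Z_\varrho(\bar t,\bar x)$, and let $H$ be its $L^\infty$-norm there. Then
$\E\,\Osc(v;Z_\rho(\bar t,\bar x))\le C\rho^{\varkappa/4}\,\E H^q$.
\end{lemma}

\begin{proof}
Assume $\E H^q<\infty$ and $\bar x=0$. Let $R=\rho^{3/4}$, $s=\bar t-R^2$ and $\tilde v_t=S_{s,t}(v_s1_{B_\varrho})$. Lemma~\ref{lem:decay}(i) gives the claimed bound for $\tilde v$.

The difference $w=v-\tilde v$ solves \eqref{eq:hom} in $B_\varrho$, with $w_s=0$ and $|w|\le2H$. Use \eqref{eq:energy} with $\Phi(y)=|y|^q$ and $\eta=(e^{-|x|/R}-e^{-\varrho/(2R)})^+$. We have $|\nabla\eta|\le R^{-1}(\eta+e^{-\varrho/(2R)})1_{B_{\varrho/2}}$. Gronwall's lemma over a time interval of length $R^2$ gives
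\[
\E\int|w_t|^q\eta^2dx\le Ce^{-\varrho/R}\,\E H^q,\qquad s\le t\le\bar t .
\]
Now $\varrho/R=\rho^{-1/4}\ge4$, so $\eta\ge e^{-1}-e^{-2}$ on $B_\rho$. Since $\rho^{-d}\exp(-\rho^{-1/4})\le C\rho^{\varkappa/4}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:camp}
Let $E$ be the product of a compact interval and a closed ball, and let $0<\beta<1$. Suppose that a random function $v$ satisfies
\[
\E\,\Osc(v;Z_\rho(t,x))\le N\rho^{d+3+\beta q}\qquad\text{for all }(t,x)\in E,\ \rho\le2^{-8}.
\]
Then $\E\|v\|^q_{C^\beta(E)}\le C\big(N+\E\|v\|^q_{L^\infty(E)}\big)$.
\end{lemma}

\begin{proof}
For each dyadic $\rho\le2^{-8}$ choose at most $C\rho^{-d-2}$ cylinders of radius $\rho$ centred in $E$, so that every cylinder of radius $\rho/2$ centred in $E$ lies in one of them. Summing the hypothesis over all chosen cylinders gives
\[
\E\sup_{\rho\le2^{-9}}\ \sup_{(t,x)\in E}\rho^{-\beta q}\,\Osc(v;Z_\rho(t,x))\le CN\sum_j2^{-j}.
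\]
By Campanato's criterion in the parabolic metric \cite{DP}, the $q$-th root of this supremum bounds the $\beta$-H\"older quotients of $v$ at small distances, up to a constant. At larger distances use $\|v\|_{L^\infty(E)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
Let $H=\|v\|_{L^\infty(Z_2(4,0))}$, $q=m\vee q_0$ and $\beta=\varkappa(q)/(8q)$. Since $\varkappa/8\ge d+3$, Lemmas~\ref{lem:local} and~\ref{lem:camp} give
\begin{equation}\label{eq:q}
\E\|v\|^q_{C^\beta(Z_1(4,0))}\le C\,\E H^q .
\end{equation}
For small $c_0$ we have $\beta_m\le\beta$ for all $m>0$. This proves the estimate for $m\ge q_0$.

For $\lambda>0$ define $v^\lambda$ as follows. On $\{|v_0|_{L^\infty}>\lambda\}$ it is zero. Otherwise it follows $v$ until $\varsigma=\inf\{t:|v_t|_{L^\infty(B_2)}>\lambda\}$, and continues as the whole-space solution starting from $v_\varsigma1_{B_2}$. Then $v^\lambda$ solves \eqref{eq:hom} in $Z_2(4,0)$, and $v^\lambda=v$ on $\{H\le\lambda\}$. By continuity in $L^2$ and Remark~\ref{rem:comp}, $|v^\lambda|\le H\wedge\lambda$. Applying \eqref{eq:q} to $v^\lambda$ shows that $v\in C^\beta$ almost surely, and that
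\begin{equation}\label{eq:lambda}
\PP\big(\|v\|_{C^\beta(Z_1(4,0))}>\lambda\big)\le\PP(H>\lambda)+C\lambda^{-q}\,\E(H\wedge\lambda)^q .
\end{equation}
For $m<q_0$, integrate this against $m\lambda^{m-1}d\lambda$.
\end{proof}

\section{Regularity up to the boundary}\label{sec:bdry}

We now state the main result. The quantity $U$ in it is controlled by Theorem~\ref{thm:sup}.

\begin{theorem}\label{thm:main}
Let A-\ref{a:dom} to A-\ref{a:data} hold, and let $u$ be the solution of \eqref{eq:spde}. There is $c_0=c_0(d,K,\kappa,\theta,p)>0$ such that the following hold for every $m>0$.
\begin{enumerate}[(i)]
\item For $0<\tau<T$, almost surely $u\in C^{\beta_m}(Q^\tau)$ and $u=0$ on $[\tau,T]\times\partial\D$. With $U=\|u\|_{L^\infty(Q^{\tau/2})}$,
\[
\E\|u\|^m_{C^{\beta_m}(Q^\tau)}\le C\,\E\big(\K+U+\Lambda(U)\big)^m .
\]
If $\phi=0$, this also holds for $\tau=0$.
\item If $\phi\in C^\delta(\bar\D)$ for some $\delta\in(0,1]$ and $\phi=0$ on $\partial\D$, then with $U=\|u\|_{L^\infty(Q^0)}$,
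\[
\E\|u\|^m_{C^{\delta\beta_m/2}(Q^0)}\le C\,\E\big(|\phi|_{C^\delta}+\K+U+\Lambda(U)\big)^m .
\]
\end{enumerate}
The constants depend only on $d,K,\kappa,\theta,p,m,T,\D$, and on $\tau$ or $\delta$ respectively.
\end{theorem}

\begin{corollary}\label{cor:NS}
Let $\D$ be a bounded Lipschitz domain and let the assumptions of \cite[Theorem 1]{NS} hold with $p>d+2$, so that $|f(y,\xi)|\le K(1+|y|)^{\alpha-1}$ with $\alpha\ge2$. Put $m=p/(\alpha-1)$. Then for $0<\tau<T$ the solution constructed there satisfies
\[
\E\|u\|^p_{L^\infty(Q^\tau)}+\E\|u\|^m_{C^{\beta_m}(Q^\tau)}\le C\,\E\big(1+|\phi|^p_{L^p}+\|f^0\|^p_{L^{p/2}}+\||g|_{\ell^2}\|^p_{L^p}\big).
\]
\end{corollary}

We first treat linear equations with zero initial value.

\begin{lemma}\label{lem:linear}
Assume A-\ref{a:dom} and A-\ref{a:coef}. Let $u$ be a Dirichlet solution of
\begin{equation}\label{eq:lin}
du=\big(\partial_j(a^{ij}\partial_iu+F^j)+b^i\partial_iu+F^0\big)dt+(\sigma^{ik}\partial_iu+g^k)dW^k
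\end{equation}
with $u_0=0$, and let $\K$ be as in Lemma~\ref{lem:moser} and almost surely finite. There is $c_0=c_0(d,K,\kappa,\theta,p)>0$ such that, for every $m>0$, almost surely $u\in C^{\beta_m}(Q^0)$ and $u=0$ on $[0,T]\times\partial\D$, and
\[
\E\|u\|^m_{C^{\beta_m}(Q^0)}\le C\,\E\K^m .
\]
\end{lemma}

\begin{proof}
Extend $u$ by zero to $(-\infty,T]\times\R^d$. Put $p'=(p+d+2)/2$ and $\epsilon=1/p'-1/p$. Enlarge $q_0$ so that $\epsilon q/2\ge\varkappa(q)/4$ for all $q\ge q_0$, and let $q=m\vee q_0$.

Fix $Z=Z_\rho(\bar t,\bar x)$ with $0\le\bar t\le T$ and $\rho\le2^{-8}$. Put $\varrho=\rho^{1/2}$, $R=\rho^{1/4}$ and $s=(\bar t-R^2)^+$. On $[s,\bar t\,]$ write $u=v+w$, where $v$ is the Dirichlet solution of \eqref{eq:hom} with $v_s=u_s$. Then $w$ solves \eqref{eq:lin} with $w_s=0$. Apply Lemma~\ref{lem:moser} with $p'$ in place of $p$ to the free terms multiplied by $1_{[s,\bar t]}$. H\"older's inequality gives
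\[
\E\|w\|^q_{L^\infty([s,\bar t]\times\D)}\le CR^{2\epsilon q}\,\E\K^q\le C\rho^{\varkappa/4}\,\E\K^q .
\]
If $s=0$, then $v=0$. Otherwise $|v|\le H:=|u_s|_{L^\infty}$, where $\E H^q\le C\E\K^q$ by Lemma~\ref{lem:moser}, and there are three cases.
\begin{itemize}
\item If $B_\varrho(\bar x)\cap\D=\emptyset$, then $v=0$ on $Z$.
\item If $B_\varrho(\bar x)\subset\D$, then $\E\,\Osc(v;Z)\le C\rho^{\varkappa/4}\E H^q$ by Lemma~\ref{lem:local}.
\item Otherwise $B_\varrho(\bar x)$ contains a point $x'\in\partial\D$. Then $Z\subset Z_{2\varrho}(\bar t,x')$ and $2\varrho\le R$, so Lemma~\ref{lem:decay}(ii) gives
\[
\E\,\Osc(v;Z)\le C(\varrho/\rho)^{d+2}(\varrho/R)^\varkappa\,\E H^q=C\rho^{\varkappa/4-(d+2)/2}\,\E H^q .
\]
\end{itemize}
Since $\varkappa/8\ge2d+4$, in every case
\[
\E\,\Osc(u;Z)\le C\rho^{d+3+\varkappa/8}\,\E\K^q .
\]
Lemmas~\ref{lem:camp} and~\ref{lem:moser} now give $\E\|u\|^q_{C^\beta(E)}\le C\E\K^q$, where $\beta=\varkappa(q)/(8q)$ and $E$ is the product of $[0,T]$ and a large ball. The continuous version vanishes on $\partial\D$, because by A-\ref{a:dom} it vanishes on a set of positive measure in every ball centred there.

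Finally, switch off the free terms when $\K_t$ reaches $\lambda$. This gives almost sure H\"older continuity, and \eqref{eq:lambda} with $\K$ in place of $H$. We conclude as in the proof of Theorem~\ref{thm:interior}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define
\[
\tilde b=b+\frac{f(u,\nabla u)-f(u,0)}{|\nabla u|^2}\,\nabla u\ 1_{\nabla u\ne0}.
\]
This field is predictable and $|\tilde b|\le2K$. The solution $u$ satisfies \eqref{eq:lin} with $\tilde b$ in place of $b$, with $F=0$ and $F^0=cu+f(u,0)+f^0$, and with $\mu u+g$ in place of $g$. We use Lemma~\ref{lem:linear} with $2K$ in place of $K$.

(i) Let $\zeta$ be a Lipschitz function of time that is $0$ on $[0,\tau/2]$ and $1$ on $[\tau,T]$. Then $\zeta u$ solves \eqref{eq:lin} with zero initial value and free terms $\zeta F^0+\zeta'u$ and $\zeta(\mu u+g)$. Their norms are at most $C(\K+U+\Lambda(U))$, so Lemma~\ref{lem:linear} gives the claim. If $\phi=0$, take $\zeta=1$.

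(ii) Write $u=v+w$, where $v$ is the Dirichlet solution of \eqref{eq:hom} with drift $\tilde b$ and $v_0=\phi$. Lemma~\ref{lem:linear} applies to $w$.

To estimate $v$, put $H=|\phi|_{C^\delta}$ and extend $\phi$ by zero. Mollify it at scale $2^{-j}$ and compose with $y\mapsto\sgn(y)(|y|-3H2^{-j\delta})^+$. The resulting functions have compact support in $\D$. Their successive differences give $\phi=\sum_{j\ge0}\psi_j$ with
\[
|\psi_j|_{L^\infty}\le CH2^{-j\delta},\qquad|\nabla\psi_j|_{L^\infty}\le CH2^{j(1-\delta)}.
\]
Let $v^j$ be the solution that starts from $\psi_j$. By \eqref{eq:dom}, $|v^j|\le CH2^{-j\delta}$ and $v=\sum_jv^j$. The process $v^j-\psi_j$ solves \eqref{eq:lin} with zero initial value and free terms bounded by $C|\nabla\psi_j|$. Hence
\[
\E\|v^j\|^m_{C^{\beta_m}}\le C2^{j(1-\delta)m}\,\E H^m .
\]
The interpolation inequality $\|\cdot\|_{C^{\delta\beta_m/2}}\le C\|\cdot\|_{L^\infty}^{1-\delta/2}\|\cdot\|^{\delta/2}_{C^{\beta_m}}$ and H\"older's inequality give
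\[
\E\|v^j\|^m_{C^{\delta\beta_m/2}}\le C2^{-j\delta m/2}\,\E H^m .
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NS}]
Move the bounded term $f(0,0)$ into $f^0$. Then A-\ref{a:f} holds with $\Lambda(y)=2K(1+y)^{\alpha-1}$. The solution of \cite{NS} and the solution of Theorem~\ref{thm:sup} both have paths in $L^\alpha(Q^s)\cap L^2(0,T;H^1_0)$ for $s>0$. It\^o's formula for the square of the norm holds in this class, as in \cite[Lemma 1]{NS}. So \eqref{eq:stab} applies and the two solutions coincide. Now combine \eqref{eq:sup2}, with both of its exponents equal to $p$, and Theorem~\ref{thm:main}(i).
\end{proof}

\section{Optimality of the exponents}\label{sec:sharp}

\begin{theorem}\label{thm:sharp}
Let $\D=(-1,1)^d$, and let $u$ be the Dirichlet solution of
\[
du=\Delta u\,dt+\sgn(x_1)\,\partial_1u\,dW,\qquad u_0=\sin(\pi x_1)\prod_{j\ge2}\cos(\pi x_j/2).
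\]
Then $|u|\le1$. There is an absolute constant $C_0$ such that for every $m\ge8$ there is $t_m\in(0,T)$ with
\[
\E\sup_{0<y<1/2}\Big(\frac{|u_{t_m}(ye_1)-u_{t_m}(0)|}{y^\beta}\Big)^m=\infty\qquad\text{whenever}\quad\beta>\frac{4\log m+C_0}m .
\]
\end{theorem}

So the order $\log m/m$ in Theorems~\ref{thm:interior} and~\ref{thm:main} cannot be improved, even in the interior and for deterministic, time-independent coefficients. We do not determine the best constant in front of it. The mechanism is that of Krylov's boundary example~\cite{Kr03}, moved to the interior by reflection. A logarithm arises for a similar reason in Kesten's work~\cite{Ke} on a Brownian particle pursued by $m$ others.

\begin{proof}
The bound $|u|\le1$ is \eqref{eq:dom}. Separating variables, we may assume $d=1$. By uniqueness $u$ is odd in $x$. So $u_t(0)=0$, and on $(0,1)$ the process $u$ is the Dirichlet solution of $du=u''dt+u'dW$. We bound it from below by a barrier, on an event of not too small probability.

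Put $A=2\sqrt{\log m}\ge2$, $\epsilon=2/m\le\frac14$ and $t_m=\min\{T/2,(8A)^{-2}\}$. For $0<\rho\le\sqrt{t_m}$ let $s(t)=t_m+\rho^2-t$ and $s_0=s(0)\in[t_m,2t_m]$. Define
\[
\psi(t,y)=(s/s_0)^\epsilon(1-G),\qquad G=\exp\big((\xi^2-A^2)/4\big),\qquad\xi=y/\sqrt s .
\]
A computation gives
\[
\tfrac12\partial_y^2\psi-\partial_t\psi=\frac{(s/s_0)^\epsilon}s\Big[\epsilon+G\Big(\frac{\xi^2}8-\frac14-\epsilon\Big)\Big].
\]
This is nonnegative. For $\xi^2\ge4$ that is clear, and for $\xi^2\le4$ we have $G\le e/m\le2\epsilon$.

Let $X_t=2A\sqrt{s_0}-W_t$ and $\underline u_t(x)=\lambda\psi(t,x-X_t)$, where $\lambda>0$ is the minimum of $\sin\pi x$ on $[A\sqrt{t_m},\frac34]$. By It\^o's formula, $\underline u$ satisfies $d\underline u=\underline u''dt+\underline u'dW$ with an additional nonpositive drift. Since $\psi>0$ only where $|y|<A\sqrt s$, and $4A\sqrt{s_0}<\frac34$, we have $\underline u_0\le u_0$ on $(0,1)$. As long as
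\begin{equation}\label{eq:tube}
A\sqrt{s(t)}<X_t<3A\sqrt{s(t)},
\end{equation}
we also have $\underline u_t\le0$ at $x=0$ and $x=1$. By Remark~\ref{rem:comp}, $\underline u\le u$ until \eqref{eq:tube} first fails. Let $\Omega_\rho$ be the event that \eqref{eq:tube} holds on all of $[0,t_m]$. On $\Omega_\rho$,
\begin{equation}\label{eq:lower}
0<X_{t_m}<3A\rho<\tfrac12,\qquad u_{t_m}(X_{t_m})\ge\lambda(1-1/m)(\rho^2/s_0)^\epsilon .
\end{equation}

It remains to bound $\PP(\Omega_\rho)$ from below. We have $\Omega_\rho=\{|W-k|<A\sqrt s\text{ on }[0,t_m]\}$, where $k(t)=2A(\sqrt{s_0}-\sqrt{s(t)})$ and $\int_0^{t_m}|k'|^2dt=A^2\log(s_0/\rho^2)$. The Cameron--Martin formula and the symmetry $W\mapsto-W$ give
\[
\PP(\Omega_\rho)\ge(\rho^2/s_0)^{A^2/2}\ \PP\big(|W|<2\sqrt s\text{ on }[0,t_m]\big).
\]
Define times $r_j$ by $s(r_j)=4^{-j}s_0$, and suppose $|W_{r_j}|\le\frac12\sqrt{s(r_j)}$. By scaling, with conditional probability at least an absolute constant $\pi_0>0$, we have both $|W|<\sqrt{s(r_j)}$ on $[r_j,r_{j+1}]$ and $|W_{r_{j+1}}|\le\frac12\sqrt{s(r_{j+1})}$. On this interval $\sqrt{s(r_j)}\le2\sqrt s$. At most $1+\log_4(s_0/\rho^2)$ such intervals cover $[0,t_m]$. Hence $\PP(\Omega_\rho)\ge c\rho^{A^2+C_1}$, where $C_1$ is absolute and $c>0$ does not depend on $\rho$.

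By \eqref{eq:lower}, the expectation in the theorem is at least
\[
c\,\rho^{A^2+C_1+2\epsilon m-\beta m}=c\,\rho^{4\log m+C_1+4-\beta m}.
\]
Take $C_0=C_1+4$ and let $\rho\to0$.
\end{proof}

\begin{remark}\label{rem:p}
The condition $p>d+2$ cannot be relaxed. Let $0\in\D$, and let $du=\Delta u\,dt+g\,dW$ with $u_0=0$ and
\[
g_{T-s}(x)=(s|\log s|)^{-1/2}\,1_{|x|<\sqrt s}\,1_{s<1/4}.
\]
Then $g\in L^{d+2}(Q^0)$. The averages of $u_T$ over balls shrinking to $0$ are centred Gaussian variables. For small $s$, the Dirichlet heat semigroup at time $s$ applied to $1_{B_{\sqrt s}}$ is bounded below at the origin. So by Fatou's lemma the variances tend to infinity, because $\int_0(s|\log s|)^{-1}ds=\infty$. Hence $u_T$ is almost surely unbounded.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ASV} A. Agresti, M. Sauerbrey and M. Veraar, A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth transport noise, arXiv:2511.12692.

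\bibitem{Bo} C. Borell, Positivity improving operators and hypercontractivity, \emph{Math. Z.} 180 (1982), 225--234.

\bibitem{DP} G. Da Prato, Spazi $\mathcal L^{(p,\theta)}(\Omega,\delta)$ e loro propriet\`a, \emph{Ann. Mat. Pura Appl.} 69 (1965), 383--392.

\bibitem{DG15} K. Dareiotis and M. Gerencs\'er, On the boundedness of solutions of SPDEs, \emph{Stoch. PDE: Anal. Comp.} 3 (2015), 84--102; arXiv:1312.3843.

\bibitem{DG17} K. Dareiotis and M. Gerencs\'er, Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs, \emph{J. Differential Equations} 262 (2017), 615--632; arXiv:1503.04472.

\bibitem{DMS} L. Denis, A. Matoussi and L. Stoica, $L^p$ estimates for the uniform norm of solutions of quasilinear SPDE's, \emph{Probab. Theory Related Fields} 133 (2005), 437--463.

\bibitem{FS} E. B. Fabes and D. W. Stroock, A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash, \emph{Arch. Rational Mech. Anal.} 96 (1986), 327--338.

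\bibitem{Ge} M. Gerencs\'er, Boundary regularity of stochastic PDEs, \emph{Ann. Probab.} 47 (2019), 804--834; arXiv:1705.05364.

\bibitem{Gr} L. Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975), 1061--1083.

\bibitem{Ha} P. Haj\l asz, Pointwise Hardy inequalities, \emph{Proc. Amer. Math. Soc.} 127 (1999), 417--423.

\bibitem{HWW} E. P. Hsu, Y. Wang and Z. Wang, Stochastic De Giorgi iteration and regularity of stochastic partial differential equations, \emph{Ann. Probab.} 45 (2017), 2855--2866.

\bibitem{Ke} H. Kesten, An absorption problem for several Brownian motions, in \emph{Seminar on Stochastic Processes, 1991}, Birkh\"auser, Boston, 1992.

\bibitem{Kr03} N. V. Krylov, Brownian trajectory is a regular lateral boundary for the heat equation, \emph{SIAM J. Math. Anal.} 34 (2003), 1167--1182.

\bibitem{Kr13} N. V. Krylov, A relatively short proof of It\^o's formula for SPDEs and its applications, \emph{Stoch. PDE: Anal. Comp.} 1 (2013), 152--174.

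\bibitem{KR} N. V. Krylov and B. L. Rozovskii, Stochastic evolution equations, \emph{J. Soviet Math.} 16 (1981), 1233--1277.

\bibitem{NS} Neelima and D. \v{S}i\v{s}ka, $L^p$-estimates and regularity for SPDEs with monotone semilinearity, \emph{Stoch. PDE: Anal. Comp.}, doi:10.1007/s40072-019-00150-w; arXiv:1705.10232.

\bibitem{TY} S. Tang and Y. Ye, Schauder estimates for parabolic SPDEs with multiplicative noise, arXiv:2612.43336.

\end{thebibliography}

\end{document}
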